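\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\kk}{\mathsf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\GO}{{\mathbf{G_O}}}
\newcommand{\GF}{{\mathbf{G_F}}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\LG}{{\check G}}
\newcommand{\Lg}{\check{\mathfrak g}}
\newcommand{\Lt}{\check{\mathfrak t}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
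\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\id}{\on{id}}
\newcommand{\Dsym}{\Sym^{[]}(\Lg)}
\newcommand{\Duh}{U_\hbar^{[]}}
\newcommand{\Dperf}{D^{\LG}_{perf}}

\title{Equivariant Satake category over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the loop rotation equivariant derived Satake category of a complex
reductive group $G$ with integer coefficients. It is monoidally equivalent to
the category of $S^1$-equivariant coherent complexes on the derived stack of
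$\LG$-local systems on the two-sphere. No prime is inverted. The Ext algebra
of the regular sheaf is the asymptotic enveloping algebra of the dual
Chevalley Lie algebra. This extends a theorem of Bezrukavnikov and Finkelberg
from fields of characteristic zero to all noetherian rings of finite global
dimension. We also give conditions under which their description by formal
dg-algebras remains valid, and show that it fails over $\ZZ$ for
$G=\on{Spin}(12)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group with affine Grassmannian $\Gr$.
Mirkovi\'c and Vilonen~\cite{MV} proved the geometric Satake equivalence over
$\ZZ$. Its derived version, due to Bezrukavnikov and
Finkelberg~\cite[Theorem~5]{BF}, assumes that the coefficients form a field of
characteristic zero. It identifies $D_\GO(\Gr)$ and $D_{\GO\rtimes\Gm}(\Gr)$
with categories of equivariant dg-modules over the symmetric algebra and the
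asymptotic enveloping algebra of $\Lg$. The proof rests on semisimplicity and
purity, and neither is available over $\ZZ$.

In characteristic zero, Koszul duality turns this answer into coherent sheaves
on the stack of $\LG$-local systems on $S^2$, with loop rotation becoming
rotation of the sphere; see~\cite{BN}, \cite[\S12]{AG}, \cite{CR}. We prove
that in this form the theorem holds over $\ZZ$ for every $G$, with its
monoidal structure and with loop rotation (Theorem~\ref{main}). The enveloping
algebra is still the cohomology of the relevant dg-algebra
(Theorem~\ref{env}), but this dg-algebra need not be formal
(Theorem~\ref{formal}).

Several results with modular coefficients precede ours. Riche~\cite{R}
described a mixed version of $D_\GO(\Gr)$, defined through parity sheaves,
without rotation and under restrictions on the characteristic; see
also~\cite{AR}, \cite{MR}, and~\cite{YZ} for integral homology.
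Closest to this paper is work in progress of Arinkin and Bezrukavnikov,
announced in~\cite{A}, on a description of the modular category $D_\GO(\Gr)$
by a derived self-intersection. We know of no earlier proof that covers the
bad primes, or that treats loop rotation outside characteristic zero.

The plan of recovering the Satake category from its action on the Whittaker
category is that of~\cite{A} and~\cite{CR}. The Whittaker category is known in
all characteristics by~\cite{BGMRR}. We add two arguments. The first shows
that the Whittaker category is the category of modules over an algebra whose
cohomology is a torsion free exterior algebra. It is modeled on classical
arguments about Hopf algebras and $H$-spaces~\cite{LS},~\cite{Br}. The second
uses the noncommutativity created by loop rotation to identify the lattice of
generators with $\Lg_\ZZ$. The functor is then built from a central functor
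with a tensor automorphism, as in~\cite{Ga},~\cite{AB}. The theorem
of~\cite{BF} over $\CC$ is an input to the proof. The counterexample to
formality was suggested by Totaro's computations for spin groups~\cite{T}.

\section{Notation and statements of the results}

\subsection{Notation}\label{notation}
The coefficient ring $\kk$ is commutative, noetherian and of finite global
dimension. We fix a pinning of $G$, with maximal torus $T$ and maximal
unipotent subgroup $N$, and put $n=\dim G$. Let $\LG$ be the split dual group
over $\kk$, with Lie algebra $\Lg\supset\Lt=X^*(T)\otimes\kk$. Let
$\GO=G(\CC[[t]])$, $\GF=G(\CC((t)))$, and let $x_0$ be the base point of
$\Gr=\GF/\GO$. The half-sum $\rho$ of positive coroots is a cocharacter of the
adjoint group. We let $\Gm$ act on $\GF$ by
\begin{equation}\label{rot}
(z\cdot g)(t)=\rho(z)\,g(zt)\,\rho(z)^{-1},
\end{equation}
and denote by $\hbar$ the generator of $H^2(B\Gm)$.

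\begin{Rem}
If $\rho$ lifts to a cocharacter of $T$, for example if the center of $G$ is
connected, then \eqref{rot} and the naive rotation define isomorphic
semidirect products. In general the two become isomorphic after pull-back
along $z\mapsto z^2$, which does not affect the equivariant derived category
if $2\in\kk^\times$. In both cases our category $D_{\GO\rtimes\Gm}(\Gr)$ is
the usual one. The twist cannot be dropped altogether. For $G=SL(2)$ and the
naive rotation, the generator of $H^4(BG,\ZZ)$ corresponds in~\cite{BF} to a
central element acting on the trivial $\Lg$-module by $\pm\hbar^2/4$, so it
does not lie in the integral enveloping algebra.
\end{Rem}

A \emph{category} is a $\kk$-linear idempotent complete stable
$\infty$-category, unless it is called \emph{ordinary}. Generation is
understood under cones, shifts and retracts. We use~\cite[\S\S4.6--4.8]{L} for
modules, duality and the Barr--Beck theorem. Put $\cP=D^b(\Rep\LG)$. A
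\emph{lattice} is a representation which is finitely generated and projective
over $\kk$. The Weyl modules $V_\lambda$ generate $\cP$. An object of
$\Ind\cP$ which is bounded below and has no cohomology is zero.

Let $\cC=D_\GO(\Gr,\kk)$ be the bounded constructible equivariant derived
category, with convolution $*$ and unit $\one$. All the sheaves on $\Gr$ that
we consider are equivariant for the universal cover of $S^1\subset\Gm$. So the
homotopy type $S^1=B\ZZ$ acts on our categories, compatibly with convolution,
and $\cC^{S^1}=D_{\GO\rtimes\Gm}(\Gr,\kk)$. We use the following facts.

(S1) \cite{MV} The perverse hearts of $\cC$ and $\cC^{S^1}$ are both
equivalent to $\Rep\LG$, compatibly with extension of scalars. Tensor product
of lattices corresponds to convolution. The Weyl and dual Weyl modules
correspond to the perverse $!$- and $*$-extensions $J_!(\lambda)$,
$J_*(\lambda)$ of the constant perverse sheaf on the orbit $\Gr_\lambda$.

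We thus have t-exact monoidal functors $\cP\to\cC^{S^1}$ and $\cP\to\cC$, both
denoted $S$. Their images generate. In particular every object of $\cC$ is
dualizable.

(S2) \cite{N} Convolution on $\cC$ extends, by fusion, to an $E_3$-monoidal
structure, which induces the fusion commutativity constraint on the heart.

We need only the underlying braided ($E_2$) structure, and no compatibility
between it and the rotation. We modify the braiding by the usual sign on odd
components, so that on lattices it becomes the flip $V\otimes W\to W\otimes V$.

\subsection{Local systems on the sphere}
The adjoint quotient $\LG/\LG$ is the loop space of $B\LG$, so $S^1$ acts on
it. The inclusion of constant loops $i:B\LG\to\LG/\LG$ is equivariant. The
derived stack of $\LG$-local systems on $S^2$ is
$$\cZ=B\LG\times_{\LG/\LG}B\LG=(1\times_\LG1)/\LG .$$
Let $\Delta:B\LG\to\cZ$ be the diagonal. The category $\Coh(\cZ)$ of bounded
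complexes with coherent cohomology is monoidal under convolution and carries
an action of $S^1$.

\begin{thm}\label{main}
For any $G$ and $\kk$ there is an $S^1$-equivariant monoidal equivalence
$$\Psi:\ D_\GO(\Gr,\kk)\cong\Coh(\cZ)$$
with $\Psi\circ S\cong\Delta_*$. Consequently there is a monoidal equivalence
$$D_{\GO\rtimes\Gm}(\Gr,\kk)\cong\Coh(\cZ)^{S^1}.$$
Both take the perverse t-structure to the standard one.
\end{thm}

\subsection{Harish-Chandra bimodules}\label{setup}
Let $\cD$ be a monoidal category with a monoidal functor $S:\cP\to\cD$. The
right adjoint $S^R:\Ind\cD\to\Ind\cP$ is lax monoidal. Put
$$\HH(\cF)=H^\bullet(S^R\cF)=\Ext^\bullet\bigl(\one,\cF*S(\cO(\LG))\bigr).$$
This is a graded $\LG$-module, and there are natural associative products
$\HH(\cF)\otimes\HH(\cG)\to\HH(\cF*\cG)$. For a lattice $V$ the projection
formula gives isomorphisms
\begin{equation}\label{proj}
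V\otimes\HH(\one)\ \xrightarrow{\sim}\ \HH(S(V))\ \xleftarrow{\sim}\
\HH(\one)\otimes V.
\end{equation}
For $\cD=\cC$ we denote the algebra $S^R\one$ by $A$ and its cohomology by
$E$. For $\cD=\cC^{S^1}$ we write $A_\hbar$, $E_\hbar$, $\HH_\hbar$.

For an algebra $R$ in $\Ind\cP$, let $\Dperf(R)$ be the category of
$R$-modules generated by the modules $V\otimes R$. Since the image of $S$
generates, the Barr--Beck theorem gives
\begin{equation}\label{BB}
\cC\cong\Dperf(A),\qquad\cC^{S^1}\cong\Dperf(A_\hbar).
\end{equation}
Let $U_\hbar$ be the $\kk[\hbar]$-algebra generated by $\Lg$ subject to
$xy-yx=\hbar[x,y]$. As in~\cite{BF}, we write $\Duh$ and $\Dsym$ for $U_\hbar$
and $\Sym(\Lg)$ with $\Lg$ and $\hbar$ in degree $2$ and zero differential.

\begin{thm}\label{env}
For any $G$ and $\kk$ there are $\LG$-equivariant isomorphisms of graded
algebras $E\cong\Dsym$ and $E_\hbar\cong\Duh$. For a lattice $V$, the bimodule
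$\HH_\hbar(S(V))=V\otimes U_\hbar$ is the free Harish-Chandra bimodule:
$xv-vx=\hbar\,x(v)$ for $x\in\Lg$, $v\in V$.
\end{thm}

Together with \eqref{BB} this has the following consequence.

\begin{cor}
For lattices $V,W$ there is a spectral sequence
$$\Ext^i_\LG\bigl(V,W\otimes(\Duh)^j\bigr)\Longrightarrow
\Ext^{i+j}_{\GO\rtimes\Gm}(S(V),S(W)),$$
and a similar one without rotation. In particular,
$H^i(\LG,\Sym^j\Lg)\Rightarrow H^{i+2j}(BG,\kk)$.
\end{cor}

\subsection{Formality}
It remains to ask when the statement of~\cite{BF} holds literally.

\begin{thm}\label{formal}
a) Suppose that the formal neighborhoods of $1\in\LG$ and $0\in\Lg$ are
$\LG$-equivariantly isomorphic as pointed formal schemes. Then there is a
monoidal equivalence $D_\GO(\Gr,\kk)\cong\Dperf(\Dsym)$.

b) Let $\kk$ be a field of characteristic $p\ge\dim G+3$. Then there is an
equivalence of categories $D_{\GO\rtimes\Gm}(\Gr,\kk)\cong\Dperf(\Duh)$.

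c) Let $G=\on{Spin}(12)$ and $\kk=\ZZ$. Then there is no triangulated
equivalence $D_\GO(\Gr,\ZZ)\cong\Dperf(\Dsym)$ which carries $S$ to the functor
$V\mapsto V\otimes\Dsym$.
\end{thm}

The hypothesis of a) holds for $GL(m)$ over any $\kk$, by $g\mapsto g-1$. It
also holds for semisimple groups over algebraically closed fields of very good
characteristic~\cite[9.3]{BR}. We do not claim that the equivalence in b) is
monoidal, and we do not determine all the pairs $(G,\kk)$ for which $A$ or
$A_\hbar$ is formal.

\subsection{Reduction to $\ZZ$}\label{base}
Each of $\cP$, $\cC$, $\cC^{S^1}$, $\Coh(\cZ)$ is generated by the objects
attached to Weyl modules, and the complexes of morphisms between these objects
commute with extension of scalars. Hence each of them, with all the structures
above, is obtained from its integral version by tensoring with $\kk$. So it is
enough to prove Theorems~\ref{main} and~\ref{env} over $\ZZ$. Until
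\S\ref{formalproof} we take $\kk=\ZZ$, and indicate extension of scalars to a
field $F$ by a subscript.

\section{Topology}

\subsection{A Whittaker sheaf}
Let $I_u\subset\GO$ be the preimage of $N$, and let
$U=t^{-\rho}I_ut^{\rho}\subset\GF$. The sum of the simple root coordinates on
$N$ defines a character $\psi:U\to\Ga$. The action \eqref{rot} preserves $U$
and $\psi$. The character is trivial on $U\cap\GO$, so it descends to a
function $\psi$ on the orbit $X=Ux_0$, which is an affine space. The set
$$X_+=\{x\in X:\ \on{Re}\psi(x)\ge0\}$$
is contractible. Let $\cW$ be the constant sheaf $\ZZ$ on $X_+$, extended by
zero to $\Gr$. It is $S^1$-equivariant. The half-plane is a substitute for the
Artin--Schreier sheaf. This is a variant of the Kirillov model of Gaitsgory
and Lysenko, in which the Casselman--Shalika equivalence is proved
in~\cite{Sa}. Our variant does not require $\rho$ to lift to $T$.

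Let $q:\Gr\times\Gr\to\GO\backslash\GF/\GO$ be the map $(g,h)\mapsto g^{-1}h$.
The category $\cC$ acts on the left on complexes of sheaves on $\Gr$ with
finite dimensional support, by
$\cF\cdot M=pr_{1!}(q^*\cF\otimes pr_2^*M)$. For $g\in\GF$ we have
\begin{equation}\label{stalk}
(\cF\cdot\cW)_{gx_0}=
R\Gamma_c\bigl(\{\on{Re}\ge0\},\ \psi_!(g_*\cF|_X)\bigr).
\end{equation}

\begin{lem}\label{CS}
For a dominant $\lambda\ne0$ the restriction of $J_!(\lambda)\cdot\cW$ to
$\overline X$ is zero.
\end{lem}

\begin{proof}
A closed half-plane has no cohomology with compact supports. By \eqref{stalk}
it suffices to show that $\psi_!(g_*J_!(\lambda)|_X)$ is a constant complex on
$\mathbb A^1$ whenever $gx_0\in\overline X$. We may assume that $\lambda$ lies
in the coroot lattice, and then that $G$ is adjoint.

The boundary of $t^\rho X=I_ut^\rho x_0$ is a union of orbits $I_ut^\nu x_0$
with $\nu$ not strictly dominant. For such $\nu$ there is a simple root
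$\alpha$ with $\langle\nu,\alpha\rangle\le0$, and the corresponding root
subgroup of $N$ fixes $t^\nu x_0$. So the stabilizer in $U$ of a point
$gx_0\in\overline X\setminus X$ contains a subgroup which $\psi$ maps
isomorphically to $\Ga$. The sheaf $g_*J_!(\lambda)$ is equivariant for this
subgroup, and the claim follows.

If $gx_0\in X$ we can take $g\in U$, and after a translation of $\mathbb A^1$
we can take $g=1$. The complex $\cG=\psi_!(J_!(\lambda)|_X)$ is equivariant for
dilations of $\mathbb A^1$, because $\rho(z)$ multiplies $\psi$ by $z$. Hence
there is a triangle
$$\underline{R\Gamma(\cG)}\to\cG\to j_!\underline Q,\qquad
j:\Gm\hookrightarrow\mathbb A^1,$$
where $Q$ is a perfect complex of abelian groups. We must show that
$Q\otimes\FF_\ell=0$ for each prime $\ell$. By~\cite[6.1]{BBD} we may replace
the ground field $\CC$ by an algebraically closed field of large positive
characteristic. After enlarging $\FF_\ell$ we have an Artin--Schreier sheaf
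$\mathcal L$, and the triangle gives
$$R\Gamma_c(X,J_!(\lambda)\otimes\psi^*\mathcal L)\cong Q\otimes\FF_\ell[-1].$$
Let $\Delta^{IW}_\nu$ be the standard Iwahori--Whittaker sheaf, extended by
zero from $I_ut^\nu x_0$. Up to a shift, the left side is the stalk at
$t^\rho x_0$ of $\Delta^{IW}_\rho*J_!(-w_0\lambda)$. By~\cite{BGMRR} (the main
theorem and its proof), for every $\ell$ and every dominant $\mu$ one has
$\Delta^{IW}_\rho*J_!(\mu)\cong\Delta^{IW}_{\rho+\mu}$. So this stalk
vanishes.
\end{proof}

Let $\cM$ be the category generated by the complexes $\cF\cdot\cW$,
$\cF\in\cC$. It is a $\cC$-module with a compatible action of $S^1$. Put
$\Phi(\cF)=\cF\cdot\cW$.

\begin{prop}\label{whit}
The functor $\Phi\circ S:\cP\to\cM$ is an equivalence.
\end{prop}

\begin{proof}
Its image generates. By duality it is enough to check that the map
$\RHom_\LG(V,\ZZ)\to\RHom(S(V)\cdot\cW,\cW)$ is an isomorphism for
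$V=V_\lambda$. For $\lambda\ne0$ both sides vanish, the right one by
Lemma~\ref{CS}. For $\lambda=0$ both are $\ZZ$, since $X_+$ is contractible.
\end{proof}

We identify $\cM$ with $\cP$ by this equivalence. Then $\Phi\circ S=\id$, and
$S(V)$ acts on $\cM$ by $V\otimes-$. It follows that $\Phi$ is t-exact, and
$H^i(\Phi\cF)$ is the representation corresponding to ${}^pH^i(\cF)$.

\subsection{The algebra $K$}
Let $\Phi^R:\Ind\cM\to\Ind\cC$ be right adjoint to $\Phi$. It is $\cC$-linear
because objects of $\cC$ are dualizable, and it is continuous and
conservative. Therefore $K=\Phi^R(\cW)$ is an algebra,
$\Phi^R\Phi(\cF)=\cF*K$, and $\Phi^R$ identifies $\Ind\cM$ with the category of
right $K$-modules in $\Ind\cC$. From $\Phi\circ S=\id$ we get two facts:
\begin{equation}\label{free}
S^R(K)=\ZZ;\quad\text{every right $K$-module has the form }S(L)*K,\
L\in\Ind\cP.
\end{equation}

\begin{lem}
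The object $K$ lies in $\cC$.
\end{lem}

\begin{proof}
Restrict $q,pr_1,pr_2$ to $\overline X\times\overline X$. By adjunction,
$$\RHom(\cF\cdot\cW,\cW)=
\RHom\bigl(\cF,\ q_*R\mathcal Hom(pr_2^*\cW,pr_1^!\cW)\bigr).$$
Here $q$ factors through $H\backslash Y$, where $Y$ is a finite union of
Schubert varieties and $H$ is a finite dimensional quotient of $\GO$. It is
representable and of finite type. The sheaf $\cW$ is semialgebraically
constructible, so the direct image is bounded with finitely generated stalks.
Being equivariant, it is constructible along the orbits.
\end{proof}

Put $\Lambda=H^\bullet(\Phi K)$ and $\Lambda_F=H^\bullet(\Phi K\otimes F)$.
These are the perverse cohomology algebras of $K$ and $K_F$. As $\Phi$ is
t-exact and is an equivalence on hearts, they vanish in negative degrees,
$\Lambda^0=\ZZ$, and $\Lambda^0_F=F$.

\begin{lem}\label{top}
For every field $F$ we have $\dim\Lambda^1_F\ge n$, and $\Lambda^i_F=0$ for
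$i>n$.
\end{lem}

\begin{proof}
Let first $F=\CC$. By~\cite[Theorem~5]{BF} (see~\cite[\S12]{AG} for reductive
groups) there is an equivalence $\cC_\CC\cong\Dperf(\Dsym)$ taking $S(V)$ to
$V\otimes\Dsym$. Let $K'$ correspond to the augmentation module, so that
$S^RK'=\CC$. The Koszul resolution shows that $H^i(\Phi K')=\bigwedge^i\Lg$.
By semisimplicity there is a map $\Phi K'\to\CC$ which is bijective on $H^0$.
The adjoint map $K'\to K_\CC$ is an isomorphism on ${}^pH^0$. So it induces an
isomorphism $S^RK'=\CC\to\CC=S^RK_\CC$, and is itself an isomorphism. Thus
$\Lambda^i_\CC\cong\bigwedge^i\Lg_\CC$. The first assertion now follows by
semicontinuity.

It remains to see that the top degree of $\Lambda_F$ does not depend on $F$.
Let $K^\vee$ be the dual of $K$, with evaluation $K^\vee*K\to\one$. Left
multiplication on $K$ makes $K^\vee$ a right $K$-module. By \eqref{free},
$K^\vee\cong S(L)*K$, whence
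$$\Phi(K^\vee)\cong L\otimes\Phi(K).$$
The unit $\one\to K$ splits after applying $\Phi$, by the triangle identity.
So $L$ is a retract of $\Phi(K^\vee)$, and $L\in\cP$.

Let $P_F$ and $Q_F$ be the Poincar\'e polynomials of $\Phi K\otimes F$ and
$L\otimes F$. Over a field the $i$-th perverse cohomology of $K^\vee$ is dual
to the $(-i)$-th perverse cohomology of $K$. Hence
$P_F(s^{-1})=Q_F(s)P_F(s)$, and $Q_F(1)=1$. A perfect complex of abelian
groups with one-dimensional cohomology over every field is $\ZZ[d]$ for some
$d$. Thus $P_F(s^{-1})=s^{-d}P_F(s)$ for all $F$. As $P_F$ is a polynomial
with constant term $1$, its degree is $d$.
\end{proof}

\subsection{Absence of torsion}
We need two elementary lemmas.

\begin{lem}\label{comm}
In the setting of \S\ref{setup}, suppose that for each lattice $V$ there is an
isomorphism of exact functors $S(V)*-\cong-*S(V)$ which is the flip on the
objects $S(W)$. Then every $\xi\in\HH(\one)$ of even degree is central in
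$\HH(\one)$, and $\xi v=v\xi$ in $\HH(S(V))$ for $v\in V$.
\end{lem}

\begin{proof}
The object $S^R\one$ is a filtered colimit of bounded complexes, and every
finitely generated representation is a quotient of a lattice. Hence
\begin{equation}\label{coeff}
\text{each element of }\HH^i(\one)\text{ is }c(w)\text{ for some }
c:S(W)\to\one[i],\ w\in W,
\end{equation}
with $W$ a lattice. If $\xi=c(w)$, then $\xi v=(c*\id)(w\otimes v)$ and
$v\xi=(\id*c)(v\otimes w)$. These agree by naturality. If $\eta=c'(w')$, then
$\xi\eta-\eta\xi=c'(\xi w'-w'\xi)=0$.
\end{proof}

By (S2) the lemma applies to $\cC$ and to $\cC_F$.

\begin{lem}\label{hopf}
Let $R=\bigoplus_{i=0}^nR^i$ be a graded algebra over a field $F$ with
$R^0=F$. Suppose there are $x_1,\dots,x_n\in R^1$ and odd derivations
$\iota_1,\dots,\iota_n$ of degree $-1$ with $\iota_a(x_b)=\delta_{ab}$. Then
$R$ is the exterior algebra on $x_1,\dots,x_n$.
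\end{lem}

\begin{proof}
Let $y$ have positive degree. Then $x_1\cdots x_ny=0$. Applying
$\iota_n\cdots\iota_1$ we get
$$y=\sum_{\emptyset\ne I\subset\{1,\dots,n\}}\pm\,x_I\,\iota_I(y),$$
where $x_I$ and $\iota_I$ are ordered products. By induction on the degree,
the $x_a$ generate $R$. Also $y=0$ if all $\iota_a$ kill $y$. This applies to
$y=x^2$ for $x\in R^1$, so $R$ is a quotient of the exterior algebra. Every
nonzero ideal of the latter contains $x_1\cdots x_n$, and this element is
nonzero in $R$ because $\iota_n\cdots\iota_1$ sends it to $1$.
\end{proof}

\begin{prop}\label{ext}
The group $\Lambda^1\cong E^2$ is free of rank $n$. The algebra $\Lambda$ is
the exterior algebra of $\Lambda^1$, and $E$ is the symmetric algebra
of $E^2$.
\end{prop}

\begin{proof}
Work first over a field $F$, and let $E_F$ be the algebra $\HH(\one)$ for
$\cC_F$. The functor $S$ preserves $\Ext^i$ between representations for
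$i\le1$. So $E_F^{<0}=0$, $E^0_F=F$ and $E^1_F=H^1(\LG,\cO(\LG))=0$.

The perverse truncations make $K_F$ a filtered algebra. Applying the lax
monoidal functor $S^R$ and using \eqref{proj} and \eqref{free}, we obtain a
first quadrant spectral sequence of algebras with second page
\begin{equation}\label{ss}
\Lambda^j_F\otimes E^i_F\Longrightarrow F,\qquad
d_2:\Lambda^j_F\otimes E^i_F\to\Lambda^{j-1}_F\otimes E^{i+2}_F .
\end{equation}
The five-term exact sequence shows that $d_2:\Lambda^1_F\to E^2_F$ is an
isomorphism. By Lemma~\ref{comm}, $E^2_F$ commutes with $\Lambda_F$. So for
each linear form $\eta$ on $E^2_F$ the map $(1\otimes\eta)\circ d_2$ is an odd
derivation of $\Lambda_F$. Thus every linear form on $\Lambda^1_F$ extends to
a derivation. By Lemmas~\ref{top} and~\ref{hopf}, $\Lambda_F$ is an exterior
algebra on $n$ generators of degree one.

In particular $\dim\Lambda_F$ does not depend on $F$. Hence $\Lambda$ is free
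over $\ZZ$ and $\Lambda_F=\Lambda\otimes F$. Squares of elements of
$\Lambda^1$ vanish, as they do over $\mathbb Q$. The map
$\bigwedge^\bullet\Lambda^1\to\Lambda$ is bijective modulo every prime, hence
bijective.

Now \eqref{ss} exists over $\ZZ$, and $d_2:\Lambda^1\cong E^2$. The central
subgroup $E^2$ defines a morphism to \eqref{ss} from the spectral sequence
whose second page is the Koszul complex $\Lambda\otimes\Sym(E^2)$. It is an
isomorphism on the column $i=0$ and on the limit. By Zeeman's comparison
theorem~\cite{Z}, $\Sym(E^2)\to E$ is an isomorphism.
\end{proof}

\section{Algebra}

\subsection{Circle actions on ordinary categories}\label{circle}
If $S^1$ acts on a category, the generator of $\pi_1(S^1)$ gives an
automorphism $\theta$ of the identity functor. It is trivial on equivariant
objects. For an ordinary category the action is the same datum as $\theta$.
For an ordinary monoidal or module category one requires $\theta$ to be
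multiplicative. A functor between such ordinary categories which commutes with
$\theta$ is equivariant in a unique way.

Write $O=\cO(\LG)$, with the conjugation action. Let
$\cH\subset\on{Perf}(\LG/\LG)$ be generated by the bundles $V\otimes O$. We
orient the circle so that $\theta$ is the tautological automorphism of
$V\otimes O$, which acts by $g$ on the fiber at $g$.

Let $\cT$ be the ordinary category of tilting $\LG$-lattices, and $\cA$ that
of the bundles $V\otimes O$ with $V\in\cT$. Tilting lattices generate $\cP$.
Tensor products of modules with good filtration have good filtrations, and so
does $O$; see~\cite[II.4, App.~B,~E]{J}. Hence $\cT$ and $\cA$ are monoidal,
and there are no higher Ext groups between their objects. So $\cP$ and $\cH$
are the idempotent completions of $K^b(\cT)$ and $K^b(\cA)$. Additive functors
from $\cT$ or $\cA$ to a stable category therefore extend uniquely to $\cP$ or
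$\cH$, together with monoidal, module and equivariant structures.

\subsection{Kernels}
The category $\cH$ acts on $\cP$ through $i^*$. Integral transforms define an
$S^1$-equivariant monoidal functor from $\Coh(\cZ)$ to the category
$\End_\cH(\cP)$ of exact $\cH$-linear endofunctors.

\begin{lem}\label{kernels}
The functor $\Coh(\cZ)\to\End_\cH(\cP)$ is an equivalence.
\end{lem}

\begin{proof}
The category $\Ind\cH$ is that of $O$-modules in $\Ind\cP$. The module
category $\Ind\cP$ is that of modules over the algebra $\ZZ\in\Ind\cH$, given
by evaluation at $1$. Hence continuous $\cH$-linear endofunctors of $\Ind\cP$
are modules in $\Ind\cP$ over $\ZZ\otimes_O\ZZ$. Such a functor preserves
$\cP$ exactly when the underlying object of the module lies in $\cP$. The
category $\Coh(\cZ)$ has the same description with $\on{QCoh}(B\LG)$ in place
of $\Ind\cP$.

The functor $\Ind\cP\to\on{QCoh}(B\LG)$ is monoidal and preserves colimits. It
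preserves $\RHom(M,M')$ for $M'\in\cP$ and $M\in\cP$, hence for $M'\in\cP$ and
all $M$. So it identifies the two categories of modules with underlying object
in $\cP$.
\end{proof}

Put $\cC'=\Coh(\cZ)$ and $S'=\Delta_*$, and let $A'$, $E'$ be the algebras
attached to this pair in \S\ref{setup}. The classical truncation of $\cZ$ is
$B\LG$. So the image of $S'$ generates $\cC'$, and the monoidal functor
\begin{equation}\label{res}
\cC'=\End_\cH(\cP)\to\End_\cP(\cP)=\cP,
\end{equation}
which is a direct image to $B\LG$, is an equivalence on hearts. The functor
$S'(V)$ is the action of $V\otimes O\in\cH$, so it commutes with all
$\cH$-linear functors. Thus Lemma~\ref{comm} applies to $\cC'$.

\begin{lem}\label{Eprime}
The algebra $E'$ is a polynomial ring on $n$ generators of degree $2$.
\end{lem}

\begin{proof}
It is the Ext algebra of the module $\ZZ$ over the dg-algebra
$\ZZ\otimes^L_O\ZZ$, with equivariance forgotten. Since $\LG$ is smooth, the
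cohomology of this dg-algebra is the exterior algebra on $\Lg^*$, placed in
degree $-1$. The Ext algebra of the latter is $\Sym(\Lg)$, with $\Sym^j$ in
total degree $2j$. The multiplicative spectral sequence from it to $E'$ has
one term in each even degree and none in odd degrees.
\end{proof}

\section{Degree 2}

\subsection{The commutator}\label{commutator}
The Gysin sequence reads
$E_\hbar^{i-2}\xrightarrow{\hbar}E_\hbar^i\to E^i\to E_\hbar^{i-1}$. As $E$ is
even and $E_\hbar^{<0}=0$, the algebra $E_\hbar$ is even, $\hbar$ is a central
nonzerodivisor, and $E_\hbar/\hbar=E$.

Let $\tilde\xi\in E^2_\hbar$ lift $\xi\in E^2$, and let $v$ be a vector in a
lattice $V$. By Lemma~\ref{comm}, the element $\tilde\xi v-v\tilde\xi$ of
$V\otimes E^2_\hbar$ vanishes modulo $\hbar$. So
\begin{equation}\label{del}
\tilde\xi v-v\tilde\xi=\hbar\,\partial(\xi)v
\end{equation}
for an endomorphism $\partial(\xi)$ of the group $V$, which does not depend on
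the lift. It is natural in $V$. By associativity of the product it satisfies
the Leibniz rule on $V\otimes W$. Hence it is an element of $\Lg$, and we have
defined a map of $\LG$-modules
$$\partial:\ E^2\to\Lg .$$

\begin{lem}\label{cartan}
The image of $\partial$ contains $\Lt=X^*(T)$.
\end{lem}

\begin{proof}
Let $x\in X^*(T)$, and let $\lambda$ be strictly dominant. Let $b$ be the
inclusion of the boundary of $\Gr_\lambda$. Then $b^*J_!(\lambda)$ lies in
perverse degrees $\le-2$ and $b^!J_*(\lambda)$ in degrees $\ge2$
\cite[1.4.23]{BBD}. So $\Ext^3(b^*J_!(\lambda),b^!J_*(\lambda))=0$, and
$$\Ext^2_{\GO\rtimes\Gm}(J_!(\lambda),J_*(\lambda))\to
H^2_{\GO\rtimes\Gm}(\Gr_\lambda)=H^2_{T\times\Gm}(t^\lambda x_0)
=X^*(T)\oplus\ZZ\hbar$$
is onto. Let $c$ map to $x$. Let $v$ be a highest weight generator of
$V_\lambda$, and $v'$ its image in the dual Weyl module. Write
$$c(v)=v'\tilde\xi+\sum w_j\tilde\xi_j,$$
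where the $w_j$ have weights smaller than $\lambda$. Then $\tilde\xi$ has
weight zero and the $\tilde\xi_j$ have positive weights. In particular
$\partial(\xi)\in\Lt$. We claim that $\partial(\xi)=-x$.

Let $\mu$ be dominant, and let $u$ be a highest weight generator of $V_\mu$.
Consider two morphisms in $\cC^{S^1}$,
$$c_1,c_2:\ J_!(\lambda)*J_!(\mu)\to J_*(\lambda)*J_!(\mu)[2].$$
The first is $c*\id$. The second is $\id*c$ conjugated by the flips, which are
morphisms of perverse sheaves and hence are equivariant. By (S2), $c_1$ and
$c_2$ agree in $\cC$. So $c_1-c_2=\hbar f$ for a morphism $f$ of perverse
sheaves. The elements $\partial(\xi_j)$ kill $u$, so \eqref{del} gives
$$f(v\otimes u)=\langle\mu,\partial(\xi)\rangle\,v'\otimes u.$$
Thus $f$ acts by $\langle\mu,\partial(\xi)\rangle$ on the stalk at
$t^{\lambda+\mu}x_0$.

Over this point both convolution maps have a single point in the fiber. So
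$c_1$ acts on the stalk by $x$. At the point $(t^\mu,t^\lambda x_0)$ of the
other convolution space, $(s,z)\in T\times\Gm$ acts on the second factor
through $(s\mu(z),z)$. So $c_2$ acts by $x+\langle\mu,x\rangle\hbar$. Therefore
$\langle\mu,\partial(\xi)\rangle=-\langle\mu,x\rangle$ for all dominant $\mu$.
\end{proof}

\begin{prop}\label{deliso}
The map $\partial:E^2\to\Lg$ is an isomorphism.
\end{prop}

\begin{proof}
Both groups are free of rank $n$. By Lemma~\ref{cartan} it suffices to show
that the image contains each root space $\Lg_\alpha=\ZZ e_\alpha$. Suppose $G$
is semisimple and simply connected, so that $\LG$ is adjoint. Then there is
$h\in\Lt$ with $\alpha(h)=1$. The image is a submodule, so it contains
$[e_\alpha,h]=-e_\alpha$.

In general let $G^{sc}$ be the simply connected cover of $[G,G]$. The weight
space $E_\alpha$ is the $G$-equivariant cohomology of the costalk at $x_0$ of
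$S(\cO(\LG)_\alpha)$, where the weight is taken for right translations. It
vanishes in degrees below $2$. Since $G$ is connected, $E^2_\alpha$ is
therefore the second nonequivariant cohomology group of this costalk. We have
$\cO(\LG)_\alpha=\cO(\LG_{ad})_\alpha$, so the costalk is the same for $G$ and
for $G^{sc}$. Thus restriction to $G^{sc}$ is bijective on $E^2_\alpha$. It is
monoidal and commutes with rotation, so it is compatible with $\partial$ and
the map $\Lg\to\Lg_{ad}$. The latter is bijective on root spaces.
\end{proof}

\subsection{Proof of Theorem~\ref{env}}
Propositions~\ref{ext} and~\ref{deliso} give $E\cong\Dsym$. The functor $\Phi$
is $S^1$-equivariant, and Proposition~\ref{whit} identifies the action on
$\cM$ with the trivial action on $\cP$. So $\Phi$ induces a $\LG$-invariant
map $E^2_\hbar\to H^2(BS^1)=\ZZ\hbar$ which fixes $\hbar$. Its kernel maps
isomorphically to $E^2$, and we identify it with $\Lg$ by $\partial$.

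Let $x,y\in\Lg\subset E^2_\hbar$. Write $y=c(w)$ as in \eqref{coeff}. The map
induced by $c$ is a $\LG$-equivariant map of bimodules, so \eqref{del} gives
$$xy-yx=c(xw-wx)=\hbar\,c(x(w))=\hbar[x,y].$$
We obtain a homomorphism $\Duh\to E_\hbar$. It is bijective modulo $\hbar$,
and $\hbar$ is a nonzerodivisor on both sides, so it is bijective. The
assertion on bimodules is \eqref{del}.\qed

\section{Topology vs Algebra}

\subsection{Endofunctors of the Whittaker category}
Let $\cE=\End_\cC(\cM)$. This is a monoidal category with an action of $S^1$.
The next lemma lets us construct functors to $\cE$ using ordinary categories.

\begin{lem}\label{discrete}
Let $F,F'\in\cE$ be such that $F(\cW)$ and $F'(\cW)$ are lattices placed in
degree zero. Then $\Ext^i_\cE(F,F')=0$ for $i<0$.
\end{lem}

\begin{proof}
Since $\Ind\cM$ is the category of right $K$-modules, evaluation at $\cW$ is a
fully faithful functor from $\cE$ to left $K$-modules in $\Ind\cM$
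\cite[4.8.4.1]{L}. Let $M_0=F(\cW)$ and $M'=F'(\cW)$. The cohomology of a left
$K$-module is a graded $\Lambda$-module. For a lattice $V$ the free module
$K\cdot V$ has cohomology $\Lambda\otimes V$.

By Proposition~\ref{ext}, $\Lambda$ is an exterior algebra. So the
$\Lambda$-module $M_0$ has the linear Koszul resolution. Let $\Omega_j$ be its
$j$-th syzygy, regraded to start in degree zero. It is free over $\ZZ$ and
generated in degree zero, and $\Omega_{j+1}$ is the kernel of
$\Lambda\otimes\Omega_j^0\to\Omega_j$ with degrees lowered by one.

Define $K$-modules inductively by
$$M_{j+1}=\on{Cone}\bigl(K\cdot H^0(M_j)\to M_j\bigr).$$
If $H^\bullet(M_j)=\Omega_j$, then $H^0(M_j)=\tau^{\le0}M_j$, so the arrow is
defined, and it is surjective on cohomology. Hence
$H^\bullet(M_{j+1})=\Omega_{j+1}$, and $M_j\to M_{j+1}$ is zero on cohomology.
The colimit of the $M_j$ is bounded below and has no cohomology, so it is
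zero.

It follows that $M_0$ is the colimit of the fibers of $M_0\to M_j$. These are
iterated extensions of free modules $K\cdot V$ on lattices. The complex
$\RHom_K(K\cdot V,M')=\RHom_\LG(V,M')$ lies in nonnegative degrees, and this
property is preserved by extensions and limits.
\end{proof}

\subsection{Construction of $\Psi$}
Since $\cC$ is braided, its action on $\cM$ is by $\cC$-linear functors, and
the resulting monoidal functor $\cC\to\cE$ is central. Let $Z:\cP\to\cE$ be its
composition with $S$, so that $Z(V)=S(V)\cdot-$. The pair $(\cE,Z)$ satisfies
the hypothesis of Lemma~\ref{comm}.

Let $\cB\subset\cE$ be the full subcategory of the objects $Z(V)$, with $V$ a
lattice. By Lemma~\ref{discrete} its mapping spaces are discrete, so it is an
ordinary additive monoidal category. By the same lemma $Z^R(\one)$ lies in
nonnegative degrees. Put $B=H^0(Z^R\one)$. Then
$$\Hom_\cB(Z(V),Z(W))=\Hom_\LG(V,W\otimes B).$$
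By Lemma~\ref{comm}, the $\LG$-algebra $B$ is commutative, and $\cB$ is the
monoidal category of equivariant $B$-modules of the form $V\otimes B$.

The connected group $S^1$ preserves the full subcategory $\cB$. Its
automorphism $\theta$ is a tensor automorphism of the functor
$V\mapsto V\otimes B$, that is, a point of $\LG(B)$. As $\theta$ is
$\LG$-equivariant, this point is an equivariant homomorphism $\gamma:O\to B$.
Extension of scalars along $\gamma$ is a monoidal functor $\cA\to\cB$. By
construction it takes the tautological automorphism to $\theta$. By
\S\ref{circle} it extends to an $S^1$-equivariant monoidal functor
$$\Theta:\ \cH\to\cE .$$
Thus $\cH$ acts on $\cM$, and this action commutes with that of $\cC$.

\begin{lem}\label{module}
The equivalence $\cP\cong\cM$ of Proposition~\ref{whit} is an
$S^1$-equivariant equivalence of $\cH$-modules.
\end{lem}

\begin{proof}
Evaluation at $\cW$ is a functor $ev$ from $\cB$ to lattices. It commutes with
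tensoring by lattices on the left, and $ev\circ Z=\id$. By the Yoneda lemma
and duality, there is an invariant linear form $\epsilon:B\to\ZZ$ such that
$ev(f)=(1\otimes\epsilon)\circ f$ for all $f:V\to W\otimes B$.

For $F\in\cE$ we have $\theta_{F(\cW)}=(\theta_F)_\cW\circ F(\theta_\cW)$. Both
$\cW$ and $S(V)\cdot\cW$ are $S^1$-equivariant, so $ev(\theta_{Z(V)})=\id$.
This says that $\epsilon\circ\gamma$ takes each matrix coefficient to its
value at $1$. Hence $ev\circ\Theta=i^*$ on $\cA$.

The two $\cA$-linear functors $i^*:\cA\to\cT$ and
$ev\circ\Theta:\cA\to S(\cT)\cdot\cW$ are thus full and essentially
surjective, and they kill the same morphisms. So $\cT\cong S(\cT)\cdot\cW$ as
ordinary $\cA$-module categories. On both $\theta$ is trivial. It remains to
apply \S\ref{circle}.
\end{proof}

By Lemmas~\ref{module} and~\ref{kernels}, the action of $\cC$ on $\cM$ is an
$S^1$-equivariant monoidal functor
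$$\Psi:\ \cC\to\End_\cH(\cM)\cong\End_\cH(\cP)\cong\cC'.$$
For a lattice $V$, the functor $\Psi S(V)$ is $V\otimes-$. Its $\cP$-linear
structure comes from the braiding, so it is the flip. Thus $\Psi S$ and $S'$
take lattices to the heart and have the same composition with \eqref{res}.
Hence $\Psi\circ S\cong S'$ as monoidal functors. In particular $\Psi$ is
t-exact.

\subsection{Proof of Theorem~\ref{main}}
The functor $\Psi$ induces a map of algebras $A\to A'$, and hence a map
$\Psi_*:E\to E'$. The functor $\Psi\circ S$ lifts $S'$ to $(\cC')^{S^1}$. By
Lemmas~\ref{comm} and~\ref{Eprime}, formula \eqref{del} also defines a map
$\partial':(E')^2\to\Lg$. Since $\Psi$ is monoidal and $S^1$-equivariant, it
preserves the commutators in \eqref{del}. So
$$\partial=\partial'\circ\Psi_* .$$
By Proposition~\ref{deliso}, $\partial'$ is surjective. Its source and target
are free of rank $n$, so it is bijective. Therefore $\Psi_*$ is bijective in
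degree $2$. Both $E$ and $E'$ are polynomial rings generated in degree $2$, so
$\Psi_*$ is an isomorphism.

The objects $A$ and $A'$ are bounded below, so $A\cong A'$. Now
$$\RHom_\cC(S(V),S(W))=\RHom_\LG(V,W\otimes A),$$
and likewise for $\cC'$. Thus $\Psi$ is fully faithful on a set of generators,
and it takes them to generators. It is therefore an equivalence. The second
equivalence follows by taking $S^1$-invariants, after extension of scalars as
in \S\ref{base}.\qed

\subsection{Proof of Theorem~\ref{formal}}\label{formalproof}
a) The groupoid $\cZ$ depends only on the formal neighborhood of $1\in\LG$
with its $\LG$-action. So it is isomorphic to $(0\times_{\Lg}0)/\LG$. By the
Koszul resolution, the functions on $0\times_{\Lg}0$ form the exterior dg Hopf
algebra $R$ on primitive generators $\Lg^*$ of degree $-1$. Thus $\Coh(\cZ)$
is the category of equivariant dg $R$-modules which are perfect over $\kk$,
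with tensor product over $\kk$.

Let $x_a$, $x^a$ be dual bases of $\Lg$ and $\Lg^*$. The Koszul duality
functor
$$M\mapsto\Bigl(M\otimes\Dsym,\ d_M+\sum x^a\otimes x_a\Bigr)$$
is monoidal and computes $\RHom_R(\kk,M)$. It takes $V$ to $V\otimes\Dsym$ and
is fully faithful on these generators. So it is an equivalence onto
$\Dperf(\Dsym)$. Now apply Theorem~\ref{main}.

\medskip

b) The projection $\pi:\cZ\to B\LG$ to one factor is affine and
$S^1$-invariant. So $\Coh(\cZ)^{S^1}$ is the category of modules in $\cP$ over
$$R=\pi_*\cO_\cZ\rtimes C_\bullet(S^1,\kk).$$
By Theorem~\ref{main}, $A_\hbar$ is the derived endomorphism algebra of the
$R$-module $\kk=H^0(R)$, or its opposite. The cohomology of $R$ is
$\bigwedge^\bullet\Lg^*\otimes H_\bullet(S^1)$. It lies in degrees
$[-n-1,0]$ and is generated in degree $-1$.

Regard $\ZZ_p$ as a discrete group. The map $B\ZZ\to B\ZZ_p$ is an isomorphism
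on homology with coefficients in $\kk$. Hence
$\on{Map}(B\ZZ_p,Y)\cong\on{Map}(B\ZZ,Y)$ for every affine derived
$\kk$-scheme $Y$: this is clear for affine spaces, and follows in general by
passing to limits. Since $\cZ=\LG\backslash\on{Map}(B\ZZ,\LG)/\LG$, we may
replace $S^1$ by $B\ZZ_p$ everywhere in the definition of $R$. So
$\mu_{p-1}\subset\ZZ_p^\times$ acts on $R$. An element $a$ acts by $a$ on
$H^{-1}(R)=(\Lg^*\oplus\kk)\otimes H_1(B\ZZ_p,\kk)$, hence by $a^j$ on
$H^{-j}(R)$.

Thus $R=\bigoplus_{j=0}^{p-2}R_j$ is a $\ZZ/(p-1)$-graded algebra. As
$n+1\le p-2$, each $R_j$ is concentrated in degree $-j$. Let
$j_1+\dots+j_r\equiv j$ modulo $p-1$. The space of maps
$R_{j_1}\otimes\dots\otimes R_{j_r}\to R_j$ in $\cP$ is discrete if
$j_1+\dots+j_r=j$, and contractible otherwise. So the algebra structure is
determined by the one on cohomology, and $R\cong H^\bullet(R)$.

Consequently $A_\hbar$ has an additional $\ZZ$-grading. The group
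$H^2(A_\hbar)=H^{-1}(R)^*$ has weight $-1$, and it generates
$H^\bullet(A_\hbar)$ by Theorem~\ref{env}. So the summand $A_{\hbar,-j}$ of
weight $-j$ has cohomology only in degree $2j$. The truncation argument
of~\cite[\S6.5]{BF} gives equivariant quasi-isomorphisms of algebras
$$A_\hbar\leftarrow\bigoplus_j\tau^{\le2j}A_{\hbar,-j}\to
H^\bullet(A_\hbar)=\Duh .$$
Now apply \eqref{BB}.

\medskip

c) Suppose such an equivalence exists. It identifies the natural map
$$e:\ H^\bullet(BG,\ZZ)=\Ext^\bullet(\one,\one)\to E^\LG$$
with $H^\bullet(R\Gamma(\LG,\Dsym))\to\Dsym^\LG$. So $e$ is surjective.

The group $G$ is simply laced and simply connected, so $\Lg_\ZZ$ is dual to
the Lie algebra of the split form of $G$ over $\ZZ$. The Chevalley restriction
map for a simple Chevalley group other than $Sp(2m)$ is an isomorphism over
any base~\cite[Theorem~1]{ChR}. With Theorem~\ref{env} this gives
$$E^\LG=\Sym(\Lt)^W=H^\bullet(BT,\ZZ)^W,$$
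where $W$ is the Weyl group.

By~\cite[Theorems~1 and~4]{BF} there is an equivariant isomorphism of graded
algebras $E_\CC\cong\Dsym_\CC$ under which $e$ becomes the restriction map $r$
from $BG$ to $BT$. By Schur's lemma it differs from ours by a scalar on $\Lg$.
So for some $a\in\CC^\times$ we have $e=a^jr$ in degree $2j$. In degree $4$
the map $r$ is an isomorphism of infinite cyclic groups, since $G$ is simple
and simply connected. Hence $a^2=\pm1$. As $-1\in W$, invariants occur only
for even $j$. So $e=\pm r$ in each degree, and
$r:H^\bullet(BG,\ZZ)\to H^\bullet(BT,\ZZ)^W$ is surjective. For
$G=\on{Spin}(12)$ this is false, by a theorem of Feshbach~\cite{F}; see
also~\cite{BW}.\qed

\begin{thebibliography}{BGMRR}

\bibitem[AR]{AR} P.~Achar, L.~Rider, \emph{The affine Grassmannian and the
Springer resolution in positive characteristic}, arXiv:1408.7050.

\bibitem[A]{A} D.~Arinkin, \emph{Satake equivalence via convolution} (work in
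progress with R.~Bezrukavnikov), notes of a lecture at the Institute for
Advanced Study, 2020.

\bibitem[AG]{AG} D.~Arinkin, D.~Gaitsgory, \emph{Singular support of coherent
sheaves and the geometric Langlands conjecture}, Selecta Math. \textbf{21}
(2015).

\bibitem[AB]{AB} S.~Arkhipov, R.~Bezrukavnikov, \emph{Perverse sheaves on
affine flags and Langlands dual group}, Israel J. Math. \textbf{170} (2009).

\bibitem[BR]{BR} P.~Bardsley, R.~Richardson, \emph{\'Etale slices for
algebraic transformation groups in characteristic $p$}, Proc. London Math.
Soc. \textbf{51} (1985).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux
pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BW]{BW} D.~Benson, J.~Wood, \emph{Integral invariants and cohomology
of $B\mathrm{Spin}(n)$}, Topology \textbf{34} (1995).

\bibitem[BN]{BN} D.~Ben-Zvi, D.~Nadler, \emph{Loop spaces and Langlands
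parameters}, arXiv:0706.0322.

\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, \emph{Equivariant Satake
category and Kostant--Whittaker reduction}, Mosc. Math. J. \textbf{8} (2008);
arXiv:0707.3799.

\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c,
S.~Riche, L.~Rider, \emph{An Iwahori--Whittaker model for the Satake
category}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[Br]{Br} W.~Browder, \emph{Torsion in $H$-spaces}, Ann. of Math.
\textbf{74} (1961).

\bibitem[CR]{CR} J.~Campbell, S.~Raskin, \emph{Langlands duality on the
Beilinson--Drinfeld Grassmannian}, arXiv:2310.19734.

\bibitem[ChR]{ChR} P.-E.~Chaput, M.~Romagny, \emph{On the adjoint quotient of
Chevalley groups over arbitrary base schemes}, arXiv:0805.2140.

\bibitem[F]{F} M.~Feshbach, \emph{The image of $H^*(BG,\ZZ)$ in $H^*(BT,\ZZ)$
for $G$ a compact Lie group with maximal torus $T$}, Topology \textbf{20}
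(1981).

\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{Construction of central elements in the
affine Hecke algebra via nearby cycles}, Invent. Math. \textbf{144} (2001).

\bibitem[J]{J} J.~C.~Jantzen, \emph{Representations of algebraic groups},
2nd ed., Amer. Math. Soc., 2003.

\bibitem[LS]{LS} R.~Larson, M.~Sweedler, \emph{An associative orthogonal
bilinear form for Hopf algebras}, Amer. J. Math. \textbf{91} (1969).

\bibitem[L]{L} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[MR]{MR} C.~Mautner, S.~Riche, \emph{Exotic tilting sheaves, parity
sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture},
arXiv:1501.07369.

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality
and representations of algebraic groups over commutative rings}, Ann. of Math.
\textbf{166} (2007).

\bibitem[N]{N} G.~Nocera, \emph{A model for the $E_3$ fusion-convolution
product of constructible sheaves on the affine Grassmannian},
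arXiv:2012.08504.

\bibitem[R]{R} S.~Riche, \emph{Kostant section, universal centralizer, and a
modular derived Satake equivalence}, arXiv:1411.3112.

\bibitem[Sa]{Sa} C.~Sandvik, \emph{A Betti geometric Casselman--Shalika
equivalence}, arXiv:2604.01423.

\bibitem[T]{T} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke
Math. J. \textbf{167} (2018).

\bibitem[YZ]{YZ} Z.~Yun, X.~Zhu, \emph{Integral homology of loop groups via
Langlands dual groups}, Represent. Theory \textbf{15} (2011).

\bibitem[Z]{Z} E.~C.~Zeeman, \emph{A proof of the comparison theorem for
spectral sequences}, Proc. Cambridge Philos. Soc. \textbf{53} (1957).

\end{thebibliography}

\end{document}
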